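\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Differential equations for Tracy--Widom distributions]
{Solution to the problem of algebraic differential equations for the Tracy--Widom $\beta$ distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Tracy--Widom distribution, $\beta$-ensemble, differentially algebraic function. Mathematics Subject Classification: 60B20 (12H05, 34M15)}

\begin{abstract}
We prove that the Tracy--Widom distribution with parameter $\beta>0$ satisfies an algebraic differential equation if and only if $\beta$ is rational. In particular, the Painlev\'e formulas for $\beta=1,2,4$ have no analogue at any irrational $\beta$.
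\end{abstract}

\maketitle

\section{Introduction}

This paper determines which Tracy--Widom distributions can be described by an algebraic differential equation. An analytic function $f$ is \emph{differentially algebraic} (DA) if
\[
Q[f]:=Q(x,f,f',\dots,f^{(r)})=0
\]
for some nonzero polynomial $Q$ with complex coefficients.

Fix $\beta>0$ and write $\Delta(a)=\prod_{i<j}(a_i-a_j)$. The Gaussian $\beta$-ensemble, scaled at its upper edge, is the random vector $a_1>\dots>a_N$ with density
\begin{equation}\label{dens}
\frac1Z\,\Delta(a)^\beta\prod_{j}e^{-\beta U(a_j)},\qquad
U(a)=\tfrac14\bigl(2\sqrt N+N^{-1/6}a\bigr)^2 .
\end{equation}
Ram\'irez, Rider and Vir\'ag \cite[Theorem 1.1]{RRV} proved that, for each $k$, the vector $(a_1,\dots,a_k)$ converges in law as $N\to\infty$. The limit consists of the first $k$ points of the Airy$_\beta$ process. Let $F_{\beta,k}$ be the distribution function of the $k$th point. Then $F_\beta=F_{\beta,1}$ is the \emph{Tracy--Widom $\beta$ distribution}.

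For $\beta=1,2,4$, Tracy and Widom \cite{TW1,TW2} expressed $F_\beta$ through a solution of the second Painlev\'e equation. Once $F_\beta$ had been constructed for all $\beta$, the following problem arose:

\begin{quote}
\emph{For which $\beta$ is $F_\beta$ governed by an algebraic ordinary differential equation, as it is in the three classical cases?}
\end{quote}

Bloemendal and Vir\'ag \cite{BV} characterized $F_\beta$ for every $\beta$ by a linear partial differential equation. For even integers $\beta$, Rumanov \cite{R1} attached to that equation a Lax pair and a system of ordinary differential equations. For $\beta=6$ this led to a representation by Painlev\'e functions \cite{R2}, studied further in \cite{GIKM,IP}. To our knowledge, no equation for $F_\beta$ has been found unless $\beta$ is $1$ or an even integer, and its existence has not been excluded for any $\beta$.

We answer the question for all $\beta$. Let $\cN_N(x)$ be the number of $a_j>x$, and let $\cN(x)$ be the same count for the Airy$_\beta$ process. Call a complex sequence $\psi(0),\psi(1),\dots$ \emph{tame} if $|\psi(k)|\le A^{k+1}$ for some $A\geq1$, and put
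\[
u_{\psi,N}(x)=\E\,\psi(\cN_N(x)),\qquad u_\psi(x)=\E\,\psi(\cN(x)).
\]
The indicator of $\{0,\dots,k-1\}$ gives $u_\psi=F_{\beta,k}$. We shall see that all these functions are entire, so an equation which holds on one interval holds everywhere.

\begin{theorem}\label{main}
Let $\beta>0$ and $k\ge1$. Then $F_{\beta,k}$ is DA if and only if $\beta$ is rational. More precisely:

\noindent (I) If $\beta$ is rational, a single algebraic differential equation is satisfied by $F_{\beta,k}$ and by the distribution functions of $a_k$ in (\ref{dens}) for all large $N$.

\noindent (II) If $\beta$ is irrational, $u_\psi$ is not DA for any nonconstant tame $\psi$.
\end{theorem}

Three remarks describe the scope of the theorem.

\noindent (i) The DA functions include the Airy function and the Painlev\'e transcendents with their tau functions. The class is closed under algebraic operations, composition, inversion and integration. So for irrational $\beta$ no finite formula built in this way gives $F_\beta$.

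\noindent (ii) The choice $\psi(k)=\gamma^k$, $0<\gamma<1$, shows that (II) also covers the largest point of the thinned Airy$_\beta$ process.

\noindent (iii) Part (I) covers values such as $\beta=3$ and $\beta=1/2$. If $q\ge k$ and $q\beta/2$ are integers, the equation has order $O(q^2(q+\beta))$. It arises by elimination. We do not write it out, and we do not claim that it has the Painlev\'e property.

\vspace{0.4cm}
One step comes from Katriel's solution of a question of Rubel \cite{K}. He places a function in a family, shows that an equation satisfied by enough members is satisfied by all of them, and carries this common equation to a limit of the family. For (I) we use his limiting argument in the positive direction, with an equation common to all $N$. For (II) we use an argument which resembles his ``alternative lemma'', but in which one member is enough. It spreads a hypothetical equation over a family with too many parameters.

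Several other ideas are borrowed. Lemma \ref{loop} is the loop equation estimate of Bourgade, Mody and Pain \cite{BMP}, whose proof we repeat in the case needed. The relations of lemma \ref{rel} are of Dotsenko--Fateev type \cite{DF}, and the truncation of such relations at roots of unity is familiar from quantum groups \cite{FW}. A related passage from constant monodromy to differential equations is made in \cite{ILT} at central charge one. Linear systems for Selberg integrals whose size grows with $N$ are also known \cite{FR}. The use of two conjugate scaling groups in (II) is modelled on the exponential torus and Stokes operators in Ramis's density theorem \cite{PS}.

\vspace{0.4cm}
Section \ref{spread} contains the general lemma behind (II). In section \ref{pure} we produce the functions to which it applies, and prove convergence in the complex plane as $N\to\infty$. In section \ref{linear} we construct, for rational $\beta$, a linear equation whose size does not depend on $N$. Theorem \ref{main} is proved in section \ref{final}.

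\section{The Spreading Lemma}\label{spread}

The result of this section says that if a sum of terms with distinct exponential rates solves an equation, then the terms can be rescaled. Put
\[
t=t(x)=\tfrac23\beta x^{3/2},\qquad 0\le\arg x\le\pi .
\]
Let $\cE$ be the algebra of entire functions $g$ with $|g(x)|\le e^{C(1+|x|^3)}$ for some $C$. It is closed under differentiation. For an integer $n\ge0$ consider the estimate
\begin{equation}\label{rate}
|g(x)|\le\exp\bigl(-n\re t+o(|t|)\bigr).
\end{equation}
Let $\cF_n$ be the space of $g\in\cE$ which satisfy (\ref{rate}) as $x\to+\infty$. Let $\cA_n$ be the subspace of those which satisfy it uniformly as $x\to\infty$ in $\im x\ge0$. Polynomials belong to $\cA_0$, and
\[
\cF_{n+1}\subset\cF_n,\qquad \cF_m\cF_n\subset\cF_{m+n},\qquad \cA_m\cA_n\subset\cA_{m+n}.
\]

\begin{lemma}\label{quasi}
The spaces $\cF_n$ and $\cA_n$ are closed under differentiation, and $\cA_n\cap\cF_{n+1}=\{0\}$.
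\end{lemma}

\noindent{\sc proof:} Let $x_0$ be real and of large modulus, and suppose (\ref{rate}) holds on $[x_0-1,x_0+1]$. Apply the two-constants theorem in each half of the disc $|x-x_0|<1$. On the arc, $\log|g|\le C|x_0|^3$. Seen from a point with $|x-x_0|\le 3|x_0|^{-3}$, the arc has harmonic measure $O(|x_0|^{-3})$. At such points, therefore,
\[
\log|g(x)|\le-n\re t(x_0)+o(|t(x_0)|).
\]
Cauchy's inequality on discs of radius $|x|^{-3}$ now gives the first assertion.

Let $g\in\cA_n\cap\cF_{n+1}$. The sector $0\le\arg x\le2\pi/3$ corresponds to the half-plane $\im t\ge0$. There $e^{(n+1/2)t}g$ is a function of $t$ of exponential type, and on the whole real $t$-axis it is $O(e^{-|t|/4})$. By Carlson's theorem \cite[\S5.8]{T}, a function of exponential type in a half-plane which decays exponentially along the boundary line is zero. \qed

\begin{lemma}\label{spreading}
Let $g_n\in\cA_n$ for $n\ge0$, and let $Q$ be a polynomial. The following are equivalent:

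\noindent (a) $Q[g_0+\dots+g_M]\in\cF_{M+1}$ for every $M\ge0$.

\noindent (b) $Q\bigl[\sum_n\eps^ng_n\bigr]=0$ as a formal power series in $\eps$.
\end{lemma}

\noindent{\sc proof:} Write $Q[\sum\eps^ng_n]=\sum\eps^mQ_m$. Then $Q_m$ lies in $\cA_m$ and involves only $g_0,\dots,g_m$. Making the same expansion for the finite sum and setting $\eps=1$, we get
\[
Q[g_0+\dots+g_M]-(Q_0+\dots+Q_M)\in\cF_{M+1}.
\]
So (b) implies (a). If (a) holds and $Q_0=\dots=Q_{M-1}=0$, then $Q_M\in\cA_M\cap\cF_{M+1}$, and $Q_M=0$ by lemma \ref{quasi}. \qed

\section{Some functions with a single exponential rate}\label{pure}

In this section $\beta>0$ is arbitrary. Constants $C,c>0$ depend only on $\beta$ and on any subscripts shown, and never on $N$. Set
\[
\omega=e^{i\pi\beta},\qquad b_n(k)=\binom kn_{\!\omega}
=\sum_{\substack{I\subset\{1,\dots,k\}\\ |I|=n}}\omega^{\#\{(i,j)\,:\,i\in I,\ j\notin I,\ j<i\}} .
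\]
These are the Gaussian binomial coefficients; see \cite{KC} for their standard identities. We have $b_n(k)=0$ for $k<n$, $b_n(n)=1$ and $|b_n(k)|\le\binom kn$. Every sequence has a unique expansion
\begin{equation}\label{inv}
\psi=\sum_{n\ge0}d_nb_n,\qquad d_n=\sum_{k\le n}(-1)^{n-k}\omega^{\binom{n-k}2}b_k(n)\psi(k).
\end{equation}
If $\psi$ is tame, so is $(d_n)$. The functions we need are
\[
f_{n,N}=u_{b_n,N},\qquad f_n=u_{b_n},
\]
and our aim is to show that $f_n\in\cA_n$. Note that $f_{0,N}=1$, and $f_{n,N}=0$ for $n>N$.

Let $1\le n\le N$. On the set $\lambda_1>\dots>\lambda_{N-n}$ define
\[
d\mu(\lambda)=\frac1Z\Delta(\lambda)^\beta\prod_je^{-\beta U(\lambda_j)}\,d\lambda,\qquad
\Pi_\lambda(z)=e^{-U(z)}\prod_j(z-\lambda_j),
\]
with $U$ and $Z$ as in (\ref{dens}). For $\im z\ge0$ let $\Pi_\lambda(z)^\beta=e^{-\beta U(z)}\prod(z-\lambda_j)^\beta$, with all arguments in $[0,\pi]$. When $z$ is real, this is $|\Pi_\lambda(z)|^\beta$ times one factor $\omega$ for each $\lambda_j>z$. Splitting the $N$ points into those indexed by $I$ and the rest, we obtain for real $x$
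\begin{equation}\label{formula}
f_{n,N}(x)=\int_{v_1>\dots>v_n>0}\Delta(v)^\beta\int\prod_{i=1}^n\Pi_\lambda(x+v_i)^\beta\,d\mu(\lambda)\,dv .
\end{equation}
The right side is continuous for $\im x\ge0$ and holomorphic for $\im x>0$. This is the reason for our choice of $\omega$.

Let $I_{n,N}(x)$ be the integral (\ref{formula}) with the integrand replaced by its modulus. For real $x$ it equals $\E\binom{\cN_N(x)}n$. To estimate it, put
\[
h=N^{-1/3},\qquad \Pi(z)=e^{-U(z)}\prod_{j=1}^N(z-a_j),\qquad s=\Pi'/\Pi,
\]
\[
\sigma(z)=\sqrt z\,\sqrt{1+h^2z/4},\qquad \Theta(z)=\int_0^z\sigma ,
\]
with principal roots. Thus $\frac12\arg z\le\arg\sigma\le\arg z$. Since $U'(z)=h^{-1}+hz/2$, we have for $y=\im z>0$
\begin{equation}\label{ims}
\sum_j|z-a_j|^{-2}+\frac h2=-\frac{\im s(z)}y\le\frac{|s(z)|}y .
\end{equation}
In particular
\begin{equation}\label{count}
\#\{j:|a_j|\le L\}\le2L|s(iL)| .
\end{equation}
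We write $\|\cdot\|_m$ for the $L^m$ norm of a random variable.

\begin{lemma}\label{loop}
Let $0<\delta\le\frac14$, $z\ne0$ and $\im z\ge\delta|\re z|$. Then for all $m\ge1$
\[
\|s(z)+\sigma(z)\|_m\le C_\delta\sqrt m/|z| .
\]
\end{lemma}

\noindent{\sc proof:} Put $D=s(z)^2-\sigma(z)^2$ and $y=\im z$. Integration by parts in (\ref{dens}), together with $\sigma^2=(U')^2-Nh$, gives
\[
\E\Bigl[\Bigl(\frac\beta2D+\Bigl(1-\frac\beta2\Bigr)\sum_j\frac1{(z-a_j)^2}\Bigr)\Phi+\sum_j\frac{\partial\Phi/\partial a_j}{z-a_j}\Bigr]=0 .
\]
Take $\Phi=D^{m-1}\overline D^{\,m}$ with $m$ a positive integer. Since $\partial D/\partial a_j=2s(z)(z-a_j)^{-2}$, (\ref{ims}) yields
\[
\E|D|^{2m}\le\frac Cy\,\E\bigl[|s||D|^{2m-1}\bigr]+\frac{Cm}{y^2}\,\E\bigl[|s|^2|D|^{2m-2}\bigr].
\]
Put $\theta=\sqrt m/y$. H\"older's inequality gives $\|D\|_{2m}\le C\theta\|s\|_{2m}$. As $|s|\le|\sigma|+|D|^{1/2}$, it follows that
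\[
\|D\|_{2m}\le C(\theta|\sigma|+\theta^2).
\]
Because $\im s<0$, we have $|s-\sigma|\ge\im\sigma\ge c_\delta|\sigma|$, and hence also $|s+\sigma|\le C_\delta|s-\sigma|$. Therefore
\[
|s+\sigma|\le C_\delta\min\bigl(|D|/|\sigma|,\ |D|^{1/2}\bigr).
\]
Use the first bound if $\theta\le|\sigma|$ and the second otherwise. In both cases $\|s+\sigma\|_{2m}\le C_\delta\theta$. \qed

\vspace{0.4cm}
We recall that if $X\ge0$ and $\|X\|_m\le K\sqrt m$ for all $m\geq 1$, then for $n>0$
\begin{equation}\label{subg}
\E e^{nX}\le2e^{CK^2n^2},\qquad \PP(X\ge n)\le2e^{-cn^2/K^2}.
\end{equation}

\begin{lemma}\label{est}
Let $1\le n\le N$, $1\le L\le N^{2/3}$ and $0<\delta\le\frac14$. Put $z^*=z+i(L+\delta|z|)$ and $\ell(z)=\log(2+|z|/L)$. Then for $\im x\ge0$
\[
I_{n,N}(x)\le\Bigl(\frac1L\int_0^\infty e^{H(x+v)}dv\Bigr)^n,
\]
where $H(z)=-\beta\re\Theta(z^*)+CL^{3/2}+C_\delta\,n\,\ell(z)^2$.
\end{lemma}

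\noindent{\sc proof:} Let $z_i=x+v_i$. Raising the imaginary part increases the modulus of each factor of $\Pi_\lambda$, so $|\Pi_\lambda(z_i)|\le|\Pi_\lambda(z_i^*)|$. Let $A_\lambda$ and $A$ be the averages of $\log|\Pi_\lambda|$ and $\log|\Pi|$ over $[0,L]$. Jensen's inequality gives
\[
1\le\Lambda\,e^{-n\beta A_\lambda}\int_{[0,L]^n}|\Delta(w)|^\beta\prod_i|\Pi_\lambda(w_i)|^\beta dw,
\qquad \Lambda=e^{\beta n^2}L^{-n-\beta\binom n2}.
\]
Multiply by $\prod|\Pi_\lambda(z_i^*)|^\beta$ and integrate against $\mu$. The points $w$ and $\lambda$ together form the $N$-point ensemble, with an ordered choice of $n$ of its points in $[0,L]$. For $w\in[0,L]$ we have
\[
\log|z_i^*-w|\ge\log L\ge\frac1L\int_0^L\log|w'-w|\,dw',
\]
so $\log|\Pi_\lambda(z_i^*)|-A_\lambda\le\log|\Pi(z_i^*)|-A$. If $J$ is the number of $a_j$ in $[0,L]$, we conclude that
\begin{equation}\label{jensen}
\int\prod_i|\Pi_\lambda(z_i)|^\beta d\mu\le\Lambda\,\E\Bigl[J^n\prod_ie^{\beta(\log|\Pi(z_i^*)|-A)}\Bigr].
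\end{equation}

Next we bound $A$ from below. For real $a$,
\[
\frac1L\int_0^L\log|w-a|\,dw-\log|iL-a|-\re\frac{L/2-iL}{iL-a}\ge-\frac{CL^2}{|iL-a|^2}.
\]
Indeed, after scaling to $L=1$ the left side is continuous in $a$ and is $O(a^{-2})$ at infinity. The corresponding Taylor remainder for $-\re U$ is $O(hL^2)$. Summing and using (\ref{ims}), we find
\[
A\ge\log|\Pi(iL)|-CL|s(iL)| .
\]

Use $J^n\le e^{nJ}$, the bound (\ref{count}), and $|\Theta(iL)|+L|\sigma(iL)|\le CL^{3/2}$. The random variable in (\ref{jensen}) is then at most
\[
\prod_i\exp\bigl(-\beta\re\Theta(z_i^*)+CL^{3/2}+X_i\bigr),
\]
where
\[
X_i=\beta\int_{iL}^{z_i^*}|s+\sigma|\,|dz|+CL|s(iL)+\sigma(iL)| .
\]
We take the path which follows the imaginary axis up to $i|z_i^*|$ and then a circle centred at $0$. Lemma \ref{loop} gives $\|X_i\|_m\le C_\delta\sqrt m\,\ell(z_i)$. By H\"older's inequality and (\ref{subg}),
\[
\E\prod_ie^{X_i}\le2\prod_ie^{C_\delta n\ell(z_i)^2}.
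\]
Finally $|\Delta(v)|=|\Delta(z)|\le L^{\binom n2}\prod_ie^{n\ell(z_i)}$. Since $\ell\ge\log2$, the modulus of the inner integrand of (\ref{formula}), integrated in $\lambda$ and multiplied by $\Delta(v)^\beta$, is at most $\prod_iL^{-1}e^{H(z_i)}$. Integration in $v$ completes the proof. \qed

\begin{lemma}\label{unif}
For all $n,N\ge1$ and $\im x\ge0$:

\noindent (a) $|f_{n,N}(x)|\le\exp\bigl(Cn(n+|x|^{3/2})\bigr)$ if $|x|\le N^{2/3}$.

\noindent (b) $\PP\bigl(\cN_N(-cn^{2/3})\ge n\bigr)\le Ce^{-cn^2}$.

\noindent (c) $|f_{n,N}(x)|\le Ce^{-cn^2}$ if $|x|\le cn^{2/3}$.
\end{lemma}

\noindent{\sc proof:} We may assume $n\le N$. If $0\le\arg z\le\pi/6$, then $|\sigma|\ge|z|^{1/2}$ and $0\le\arg(z\sigma)\le\pi/3$. Integrating along a ray, we get
\begin{equation}\label{theta}
\re\Theta(z)\ge\tfrac13|z|^{3/2}\qquad(0\le\arg z\le\pi/6).
\end{equation}
Take $\delta=\frac14$ and $L=\max(n^{2/3},|x|)$ in lemma \ref{est}. For $v\ge20$, (\ref{theta}) applies to $(x+Lv)^*$. For $0\le v\le20$ we have $|\Theta((x+Lv)^*)|\le CL^{3/2}$. Since $n\le L^{3/2}$, it follows that
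\begin{equation}\label{Hbound}
H(x+Lv)\le L^{3/2}(C_1-v)\qquad(v\ge0)
\end{equation}
for a constant $C_1>0$. This proves (a).

Now take $L=n^{2/3}$ and $K=C_1+1$. Lemma \ref{est} at the point $KL$, with (\ref{Hbound}) for $x=0$, gives
\[
\PP(\cN_N(KL)\ge n)\le I_{n,N}(KL)\le e^{-n^2}.
\]
By (\ref{count}), lemma \ref{loop} and (\ref{subg}), the interval $[-KL,KL]$ contains at most $Cn$ points, except with probability $2e^{-cn^2}$. So for a fixed integer $K'$ we have
\[
\PP\bigl(\cN_N(-Kn^{2/3})\ge K'n\bigr)\le3e^{-cn^2}.
\]
Replacing $n$ by $\lfloor n/K'\rfloor$ gives (b).

By (b) there is $c_0\in(0,1)$ such that, for real $x\ge-c_0n^{2/3}$,
\[
|f_{n,N}(x)|\le\sum_{k\ge n}2^k\,\PP(\cN_N(x)\ge k)\le Ce^{-cn^2}.
\]
By (a), $|f_{n,N}|\le e^{Cn^2}$ on the upper half-disc of radius $c_0n^{2/3}$. The two-constants theorem gives (c) on a proportionally smaller half-disc. \qed

\begin{theorem}\label{sectors}
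Let $\psi$ be tame.

\noindent (a) The functions $u_{\psi,N}$ and $u_\psi$ are entire, $u_{\psi,N}\to u_\psi$ locally uniformly on $\C$, and $u_\psi\in\cE$.

\noindent (b) If $\psi(k)=0$ for $k<n$, then $u_\psi\in\cF_n$.

\noindent (c) We have $f_n\in\cA_n$ for all $n$, and infinitely many $f_n$ are nonzero.
\end{theorem}

\noindent{\sc proof:} (a) By linearity we may assume that $\psi$ is real. By (\ref{inv}) and (\ref{formula}), $u_{\psi,N}=\sum d_nf_{n,N}$ extends to the upper half-plane. By Schwarz reflection it is entire.

Let $|x|\le N^{2/3}$. Apply lemma \ref{unif}(c) to the terms with $|x|\le cn^{2/3}$, and lemma \ref{unif}(a) to the others. This gives
\[
|u_{\psi,N}(x)|\le e^{C_\psi(1+|x|^3)} .
\]
By \cite{RRV}, $\cN_N(x)\to\cN(x)$ in law for all real $x$ outside a countable set. Lemma \ref{unif}(b) gives uniform integrability, and shows that $\cN(x)$ has all exponential moments. So $u_{\psi,N}(x)\to u_\psi(x)$ at these points. By Vitali's theorem, $u_{\psi,N}$ converges locally uniformly to a function in $\cE$. This function equals $u_\psi$ on all of $\R$, because $u_\psi$ is right-continuous.

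For the other two parts we first show that, for fixed $n\geq 1$,
\begin{equation}\label{sharp}
\limsup_{N\to\infty}I_{n,N}(x)\le\exp\bigl(-n\re t+o(|t|)\bigr)
\end{equation}
uniformly as $x\to\infty$ in $\im x\ge0$. Take $L=1$ in lemma \ref{est} and let $N\to\infty$. Then $\beta\Theta(z)\to t(z)$, and (\ref{theta}) allows us to pass to the limit under the integral. The limit of $H(z)$ is at most
\[
-\re t(z)+C\delta|t(z)|+C_{\delta,n}.
\]
The function $\re t(x+v)$ is nondecreasing in $v$. For $v\ge10|x|$ it is at least $|t(x)|+\frac12|t(x+v)|$. So for small $\delta$ the limiting integral is at most
\[
C_{\delta,n}(1+|x|)\exp\bigl(-\re t(x)+C\delta|t(x)|\bigr).
\]
As $\delta$ is arbitrary, (\ref{sharp}) follows.

(b) By (\ref{sharp}), $\PP(\cN(x)\ge n)\le e^{-nt+o(t)}$ as $x\to+\infty$. If $|\psi(k)|\le A^{k+1}$, then for $x\ge0$ and every $p>1$
\[
|u_\psi(x)|\le\|A^{\cN(0)+1}\|_p\;\PP(\cN(x)\ge n)^{1-1/p}.
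\]
Since $p$ may be arbitrarily large, $u_\psi\in\cF_n$.

(c) That $f_n\in\cA_n$ follows from (a) and (\ref{sharp}). Let $\psi$ be the indicator of $\{k,k+1,\dots\}$. Its coefficients $d_n$ vanish for $n<k$, so Fubini's theorem gives $1-F_{\beta,k}=\sum_{n\ge k}d_nf_n$ on $\R$. The left side is not identically zero. Hence $f_n\ne0$ for some $n\ge k$. \qed

\section{Construction of a linear differential equation of bounded size}\label{linear}

In this section $\kappa=\beta/2$ is rational, $q$ is a positive integer with $q\kappa\in\mathbb Z$, and $N>q$. We put $\zeta=e^{i\pi\kappa}$, so that $\omega=\zeta^2$ and $\omega^q=1$. It is convenient to use the unscaled measures
\[
d\nu_N=\Delta(\lambda)^{2\kappa}e^{-\sum\lambda_j^2}\,d\lambda,\qquad\lambda_1>\dots>\lambda_N .
\]
Fix $\xi\in\R$. Let $C_{N,n}$ be the set where exactly $n$ of the $\lambda_j$ exceed $\xi$. For $z\notin\R$ define, with principal powers,
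\begin{align*}
\Psi_n(z)&=\int_{C_{N,n}}\prod_j(z-\lambda_j)^{-\kappa}\,d\nu_N,\\
R_n(z)&=(\zeta-\zeta^{-1})\int_{C_{N-1,n}}\prod_j(z-\lambda_j)^{-\kappa}\int_0^\infty v^{-\kappa}g_\lambda(z+v)\,dv\,d\nu_{N-1},
\end{align*}
where $g_\lambda(w)=e^{-w^2}\prod_{j=1}^{N-1}(w-\lambda_j)^{2\kappa}$. Define $L_n$ like $R_n$, with $z-v$ in place of $z+v$.

The inner integrals converge only for $\kappa<1$. In general we fix an integer $M$ with $\kappa<M\le\kappa+1$ and interpret them by integration by parts:
\begin{equation}\label{parts}
\int_0^\infty v^{-\kappa}g_\lambda(z\pm v)\,dv=\frac{(\mp1)^M}{(1-\kappa)\cdots(M-\kappa)}\int_0^\infty v^{M-\kappa}g_\lambda^{(M)}(z\pm v)\,dv .
\end{equation}
The factor $\zeta-\zeta^{-1}=2i\sin\pi\kappa$ cancels the poles. Thus $\Psi_n,R_n,L_n$ are holomorphic in $z\notin\R$, and also in $\kappa$ on the strip $0<\re\kappa<M$.

\begin{lemma}\label{growth}
Let $y=|\im z|$ and $0\le j\le2q$. The following estimates hold, with implied constants which may depend on $N$ and $\xi$.

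\noindent (a) For some $B$, which may also depend on $N$, the functions $\Psi_n^{(j)}$, $e^{z^2}R_n^{(j)}$ (for $\re z\ge0$) and $e^{z^2}L_n^{(j)}$ (for $\re z\le0$) are $O((|z|+1/y)^B)$.

\noindent (b) On bounded sets, $\Psi_n^{(j)}$, $R_n^{(j)}$ and $L_n^{(j)}$ are $O(y^{-\kappa-M-j})$.

\noindent (c) As $z=iy\to i\infty$, we have $\Psi_n^{(j)}=O(y^{-N\kappa})$ and $e^{z^2}R_n^{(j)}=O(y^{N\kappa+M+j})$.
\end{lemma}

\noindent{\sc proof:} Differentiate under the integral sign, using (\ref{parts}). Each derivative of $\prod(z-\lambda_l)^{-\kappa}$ costs a factor $O(1/y)$. Each derivative of $g_\lambda(z\pm v)$ costs a factor $O(|z|+v+1/y)$. Moreover $|e^{-(z\pm v)^2}|\le|e^{-z^2}|e^{-v^2}$ when $\pm\re z\ge0$. Together with
\[
|z-\lambda_l|\ge y,\qquad |z\pm v-\lambda_l|\le(1+|z|)(1+v+|\lambda_l|),
\]
this gives (a) and (c).

For (b), let $\lambda_i$ be the point nearest to $z$. Then $|\lambda_l-\lambda_i|\le2|z-\lambda_l|$ for all $l$. So $\Delta(\lambda)^{2\kappa}\prod_l|z-\lambda_l|^{-\kappa}$ is at most $y^{-\kappa}$ times a function of $\lambda$ of polynomial growth. The at most $M+j$ derivatives cost a further $O(y^{-M-j})$. \qed

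\vspace{0.4cm}
Superscripts $\pm$ will denote restrictions to the upper and lower half-planes, and also boundary values on $\R$. These exist as distributions by (b). We recall that two such functions with the same boundary value on an interval are analytic continuations of each other across it \cite[\S3.1]{H}.

\begin{lemma}\label{rel}
Let $0\le n<N$. In the two half-planes,
\begin{equation}\label{r1}
L_n^\pm+\zeta^{\mp1}R_n^\pm=(\zeta-\zeta^{-1})\Bigl(\Psi_{n+1}^\pm\sum_{i=0}^n\omega^{\pm i}+\Psi_n^\pm\sum_{i=n}^{N-1}\omega^{\pm i}\Bigr).
\end{equation}
On $(\xi,\infty)$,
\begin{equation}\label{r2}
\Psi_0^+=\Psi_0^-,\qquad R_n^+=R_n^-=\Psi_{n+1}^--\Psi_{n+1}^+ .
\end{equation}
On $(-\infty,\xi)$,
\begin{equation}\label{r3}
\zeta^{1-N}L_n^+=\zeta^{N-1}L_n^-=\zeta^N\Psi_n^+-\zeta^{-N}\Psi_n^- .
\end{equation}
\end{lemma}

\noindent{\sc proof:} These identities do not require $\kappa$ to be rational. Estimate (b) of lemma \ref{growth} holds locally uniformly on the strip $0<\re\kappa<M$, with $\re\kappa$ in the exponent. So the boundary values depend holomorphically on $\kappa$, and it suffices to treat $0<\kappa<1$. In that case all the integrals converge absolutely up to the real axis.

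For (\ref{r1}), move the line of integration in $\int(z-w)^{-\kappa}g_\lambda(w)\,dw$ from $\im w=\im z$ to $\R$. The first line produces the left side. On $\R$ the variable $w$ becomes an $N$th point, and $g_\lambda$ has phase $\omega^{\pm i}$ when $i$ of the other points lie above $w$. Here $0\le i\le n$ if $w>\xi$, and $n\le i\le N-1$ if $w<\xi$. This produces the right side.

For real $z$, let $A_{m,n}$ be the integral of $\prod|z-\lambda_j|^{-\kappa}d\nu_N$ over the part of $C_{N,n}$ where exactly $m$ points exceed $z$. Then
\[
\Psi_n^\pm=\sum_m\zeta^{\mp m}A_{m,n}.
\]
If $z>\xi$, we treat $z+v$ as an $N$th point and find
\[
R_n^\pm=(\zeta-\zeta^{-1})\sum_m\zeta^{\mp(m-1)}\sum_{i=0}^{m-1}\omega^{\pm i}A_{m,n+1}=\sum_m(\zeta^m-\zeta^{-m})A_{m,n+1}.
\]
If $z<\xi$, we treat $z-v$ in the same way and find
\[
L_n^\pm=(\zeta-\zeta^{-1})\sum_m\zeta^{\mp m}\sum_{i=m}^{N-1}\omega^{\pm i}A_{m,n}
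=\zeta^{\pm(N-1)}\sum_m(\zeta^{N-m}-\zeta^{m-N})A_{m,n}.
\]
These formulas give (\ref{r2}) and (\ref{r3}). \qed

\begin{theorem}\label{ode}
The functions $\Psi_0^+,\dots,\Psi_{q-1}^+$ satisfy a common nontrivial linear homogeneous differential equation in $z$ of order at most $2q$. Its coefficients are polynomials of degree at most $B_0$, where $B_0=O(q(q+\kappa))$ does not depend on $N$ or $\xi$.
\end{theorem}

\noindent{\sc proof:} Let $V^\pm$ be the span of the $\Psi_n^\pm$ and $R_n^\pm$ with $0\le n<q$. Let $V_0^\pm$ be the span of these $\Psi_n^\pm$ alone.

The coefficient of $\Psi_{n+1}^\pm$ in (\ref{r1}) equals $\pm\zeta^{\mp1}(\omega^{\pm(n+1)}-1)$. It vanishes for $n=q-1$, and this is where rationality is used. It follows that $V^\pm$ is also spanned by the $\Psi_n^\pm$ and $L_n^\pm$ with $n<q$. By (\ref{r2}) and (\ref{r3}), analytic continuation across either half-line maps $V^+$ bijectively onto $V^-$.

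We next compare dimensions. If $(p_1,\dots,p_N)$ has the Dirichlet distribution with all parameters $\kappa$, the classical Dirichlet integral gives
\[
\prod_j(z-\lambda_j)^{-\kappa}=\E\Bigl(z-\sum_jp_j\lambda_j\Bigr)^{-N\kappa}.
\]
So a linear combination $\sum c_n\Psi_n$ has the form $\int(z-w)^{-N\kappa}d\rho(w)$, where $\rho$ is a complex measure on $\R$ with exponential moments. Suppose the combination vanishes in one half-plane. Its expansion along the imaginary axis shows that all moments of $\rho$ vanish, so $\rho=0$. The combination then vanishes in both half-planes, and $\sum c_nL_n^\pm=0$ by (\ref{r3}). Consequently the numbers
\[
d_0=\dim V_0^\pm,\qquad d_1=\dim V^\pm/V_0^\pm
\]
do not depend on the sign, and
\begin{equation}\label{balance}
d_1\le d_0\le q .
\end{equation}

Put $d=d_0+d_1\geq 1$. Choose a basis of $V^+$ and form the matrix of its derivatives of orders $0,\dots,d$. Let $W_j$ be the minor which omits the derivatives of order $j$. Then $W_d\ne0$, and every $\Psi\in V^+$ satisfies
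\begin{equation}\label{wr}
\sum_{j=0}^d(-1)^jW_j\Psi^{(j)}=0 .
\end{equation}
A change of basis multiplies all the $W_j$ by one nonzero constant. In particular, continuation around $\xi$ multiplies them by some $e^{2\pi i\alpha}$ with $0\le\re\alpha<1$. Hence the functions
\[
P_j(z)=(z-\xi)^{-\alpha}e^{d_1z^2}W_j(z)
\]
are holomorphic on $\C\setminus\{\xi\}$.

In each of the four quadrants choose a basis made of $d_0$ of the $\Psi_n$, together with $d_1$ of the $R_n$ (if $\re z\ge0$) or of the $L_n$ (if $\re z\le0$). Lemma \ref{growth}(a) then gives $P_j=O((|z|+1/y)^B)$ for some integer $B$.

This forces $P_j$ to be a Laurent polynomial in $z-\xi$. Indeed $|(z-\xi)^2-r^2|=2ry$ on the circle $|z-\xi|=r$. Apply the maximum principle to
\[
\bigl((z-\xi)^2-r^2\bigr)^B\bigl((z-\xi)^2-9r^2\bigr)^BP_j(z)
\]
on the annulus $r\le|z-\xi|\le3r$. It bounds $P_j$ on $|z-\xi|=2r$ by a fixed power of $r+1/r$.

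By lemma \ref{growth}(b), the pole of $P_j$ at $\xi$ has order at most $1+2q(\kappa+M+2q)$. By lemma \ref{growth}(c) and (\ref{balance}), its degree at infinity is at most
\[
(d_1-d_0)N\kappa+d_1(M+2q)\le q(M+2q).
\]
Replacing $W_j$ by $P_j$ in (\ref{wr}) and clearing the pole gives the required equation. \qed

\section{Proof of the main theorem}\label{final}

We begin with the rational case. The equation in $z$ is converted into an equation in $\xi$, which is then carried through two limits.

\vspace{0.4cm}
\noindent{\sc proof of theorem \ref{main}(I):} Choose $q\ge k$ with $q\kappa\in\mathbb Z$, and let $N>q$. Put $\Psi(z,\xi)=\sum_{n<k}\Psi_n^+$. The substitution $\lambda_j\mapsto\lambda_j+\xi$ shows that $\Psi$ is smooth in $\xi$. It satisfies the following standard equation of Belavin--Polyakov--Zamolodchikov type:
\begin{equation}\label{pde}
\kappa\,\partial_\xi\Psi=(z-\xi)\bigl(\partial_z^2\Psi+2z\,\partial_z\Psi+2N\kappa\Psi\bigr).
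\end{equation}
To check this, let $G=\prod_j(z-\lambda_j)^{-\kappa}\Delta(\lambda)^{2\kappa}e^{-\sum\lambda_j^2}$. Direct differentiation gives
\[
\kappa\sum_j\frac{\partial}{\partial\lambda_j}\frac G{z-\lambda_j}=\partial_z^2G+2z\,\partial_zG+2N\kappa G .
\]
Over the domain of integration, $\sum_j\partial G/\partial\lambda_j$ integrates to $\partial_\xi\Psi$. The vector field with components $G\cdot\bigl((z-\lambda_j)^{-1}-(z-\xi)^{-1}\bigr)$ has no flux through the boundary, and (\ref{pde}) follows.

Iterating (\ref{pde}), we express each $\partial_\xi^j\Psi$ as a fixed polynomial in $z,\xi,N$ and the $z$-derivatives of $\Psi$. Suppose the equation of theorem \ref{ode} has order $d$. Away from the zeros of its leading coefficient, each $z$-derivative of $\Psi$ is a fixed rational function of $z$, of the numerical coefficients of that equation, and of $\Psi,\dots,\partial_z^{d-1}\Psi$.

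Adding two free parameters $\gamma,\tau$, we have at most
\[
m=(2q+1)(B_0+1)+2q+5
\]
quantities in all. So the vector
\begin{equation}\label{jet}
\bigl(\gamma\,\tau^j\,\partial_\xi^j\Psi(z,\xi)\bigr)_{0\le j\le m}\in\C^{m+1}
\end{equation}
lies in the image of one of at most $2q$ rational maps from $\C^m$, one for each $d$. These maps depend only on $\kappa$ and $q$. Each image lies in an algebraic hypersurface. Hence one nonzero polynomial $Q$ vanishes on (\ref{jet}) for all $N>q$ and all $\xi,\gamma,\tau$, and by continuity for all $z$ with $\im z>0$.

The substitution $\lambda=\sqrt{\beta N}+\tau a$, with $\tau=\frac12\sqrt\beta N^{-1/6}$, turns $\nu_N$ into a multiple of (\ref{dens}). Take this $\tau$, take $\gamma=z^{N\kappa}/\int d\nu_N$ and $\xi=\sqrt{\beta N}+\tau x$, and let $z\to i\infty$. By dominated convergence, (\ref{jet}) tends to the vector of derivatives at $x$ of $u_N(x)=\PP(a_k\le x)$. Thus
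\[
Q(u_N,u_N',\dots,u_N^{(m)})=0\qquad\text{for all }N>q .
\]
By theorem \ref{sectors}(a), $u_N\to F_{\beta,k}$ together with all derivatives. So $F_{\beta,k}$ satisfies the same equation. \qed

\vspace{0.4cm}
For the irrational case we compare the sequences $b_n$ with their complex conjugates $\bar b_n$. For $\eps\ne0$, define operators on the space of all sequences, acting term by term on expansions in the $b_n$ or in the $\bar b_n$:
\[
T_\eps b_n=\eps^nb_n,\qquad T_\eps'\bar b_n=\eps^n\bar b_n,\qquad
Yb_n=\omega^{-n}(1-\omega^n)(1-\omega^{n+1})\,b_{n+1}.
\]
Clearly $T_\eps YT_\eps^{-1}=\eps Y$.

\begin{lemma}\label{comm}
If $\beta$ is irrational, then $T'_\omega T_\omega^{-1}=1+Y$.
\end{lemma}

\noindent{\sc proof:} Write $(w)_j=\prod_{i=0}^{j-1}(1-w\omega^i)$. We use the standard identities
\begin{gather*}
\bar b_n(k)=\omega^{-n(k-n)}b_n(k),\qquad w^l=\sum_jb_j(l)\prod_{i=0}^{j-1}(w-\omega^i),\\
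b_n(k)\,b_j(k-n)=b_j(n+j)\,b_{n+j}(k).
\end{gather*}
With $w=\omega^{-n}$ and $l=k-n$ they give
\[
\bar b_n=\sum_{j\ge0}\omega^{-nj}\frac{(\omega^n)_j(\omega^{n+1})_j}{(\omega)_j}\,b_{n+j}=S(Y)b_n,
\qquad S(w)=\sum_{j\ge0}\frac{\omega^{\binom j2}}{(\omega)_j}w^j .
\]
The denominators are nonzero because $\omega$ is not a root of unity. Thus $T'_\eps=S(Y)T_\eps S(Y)^{-1}$, and so
\[
T'_\omega T_\omega^{-1}=S(Y)S(\omega Y)^{-1}.
\]
Comparing coefficients shows that $S(w)=(1+w)S(\omega w)$. \qed

\vspace{0.4cm}
\noindent{\sc proof of theorem \ref{main}(II):} Suppose that $Q[u_\phi]=0$, where $\phi$ is tame and nonconstant and $Q\ne0$ has order $r$. Let $\Sigma$ be the set of all sequences $\psi$, tame or not, such that
\begin{equation}\label{sigma}
Q[u_{\psi_M}]\in\cF_{M+1}\qquad\text{for every }M\ge0.
\end{equation}
Here $\psi_M$ is any tame sequence which agrees with $\psi$ on $\{0,\dots,M\}$. By theorem \ref{sectors}(b) and lemma \ref{quasi}, the choice of $\psi_M$ does not matter. In particular $\phi\in\Sigma$.

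If $\psi=\sum d_nb_n$, we may take $\psi_M=\sum_{n\le M}d_nb_n$. Theorem \ref{sectors}(c) and the spreading lemma \ref{spreading} then show that
\begin{equation}\label{crit}
\psi\in\Sigma\iff Q\Bigl[\sum_n\eps^nd_nf_n\Bigr]=0\ \text{ as a formal series in }\eps .
\end{equation}
Hence $\Sigma$ is invariant under every $T_\eps$.

Complex conjugation carries $\Sigma$ to the corresponding set for the conjugate polynomial $\overline Q$, since (\ref{sigma}) is a condition on the real axis. That set is also invariant under every $T_\eps$. Therefore $\Sigma$ is invariant under every $T'_\eps$ as well.

By lemma \ref{comm}, $\Sigma$ is invariant under $1+Y$, and hence under $T_\eps(1+Y)T_\eps^{-1}=1+\eps Y$. Taking products, we see that it is invariant under $P(Y)$ for every polynomial $P$ with $P(0)=1$.

Write $\phi=\sum d_nb_n$. As $\phi$ is nonconstant, there is a least $p\ge1$ with $d_p\ne0$. We have $Yb_0=0$. Since $\omega$ is not a root of unity, $Yb_n$ is a nonzero multiple of $b_{n+1}$ for $n\ge1$. So for $j\ge1$ the expansion of $Y^j\phi$ begins with a nonzero multiple of $b_{p+j}$. By the choice of $P$ we can therefore give any prescribed values to the coefficients of $b_{p+1},\dots,b_M$ in $P(Y)\phi$.

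The $M$th condition in (\ref{sigma}) involves only the coefficients up to $b_M$. We conclude that
\[
d_0b_0+d_pb_p+\sum_{n>p}c_nb_n\in\Sigma\qquad\text{for all }c_{p+1},c_{p+2},\ldots\in\C .
\]

By theorem \ref{sectors}(c) we can choose $p<n_0<\dots<n_r$ with all $f_{n_i}\ne0$. These functions are linearly independent. Indeed, the first nonzero term of a linear relation among them would lie in some $\cA_n\cap\cF_{n+1}$, contrary to lemma \ref{quasi}. For a finite sum we may put $\eps=1$ in (\ref{crit}), and so
\[
Q\Bigl[d_0+d_pf_p+\sum_{i=0}^rc_if_{n_i}\Bigr]=0\qquad\text{for all }(c_0,\dots,c_r)\in\C^{r+1}.
\]
Let $x$ be a point where the Wronskian of $f_{n_0},\dots,f_{n_r}$ is nonzero. As the $c_i$ vary, the derivatives of orders $0,\dots,r$ of these solutions at $x$ fill out $\C^{r+1}$. Hence $Q(x,\cdot)$ is the zero polynomial. This holds for infinitely many $x$, so $Q=0$, a contradiction. \qed

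\begin{thebibliography}{99}

\bibitem{BV} A. Bloemendal \& B. Vir\'ag, \emph{Limits of spiked random matrices I}, Probab. Theory Related Fields {\bf156} (2013), 795--825.

\bibitem{BMP} P. Bourgade, K. Mody \& M. Pain, \emph{Optimal local law and central limit theorem for $\beta$-ensembles}, Comm. Math. Phys. {\bf390} (2022), 1017--1079.

\bibitem{DF} Vl.S. Dotsenko \& V.A. Fateev, \emph{Conformal algebra and multipoint correlation functions in 2D statistical models}, Nuclear Phys. B {\bf240} (1984), 312--348.

\bibitem{FW} G. Felder \& C. Wieczerkowski, \emph{Topological representations of the quantum group $U_q(sl_2)$}, Comm. Math. Phys. {\bf138} (1991), 583--605.

\bibitem{FR} P.J. Forrester \& E.M. Rains, \emph{A Fuchsian matrix differential equation for Selberg correlation integrals}, Comm. Math. Phys. {\bf309} (2012), 771--792.

\bibitem{GIKM} T. Grava, A. Its, A. Kapaev \& F. Mezzadri, \emph{On the Tracy--Widom$_\beta$ distribution for $\beta=6$}, SIGMA {\bf12} (2016), 105.

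\bibitem{H} L. H\"ormander, `The Analysis of Linear Partial Differential Operators I', 2nd ed., Springer-Verlag, 1990.

\bibitem{ILT} N. Iorgov, O. Lisovyy \& J. Teschner, \emph{Isomonodromic tau-functions from Liouville conformal blocks}, Comm. Math. Phys. {\bf336} (2015), 671--694.

\bibitem{IP} A. Its \& A. Prokhorov, \emph{On $\beta=6$ Tracy--Widom distribution and the second Calogero--Painlev\'e system}, arXiv preprint, 2020.

\bibitem{KC} V. Kac \& P. Cheung, `Quantum Calculus', Springer-Verlag, 2002.

\bibitem{K} G. Katriel, \emph{Solution to Rubel's question about differentially algebraic dependence on initial values}, arXiv preprint, October 2002.

\bibitem{PS} M. van der Put \& M.F. Singer, `Galois Theory of Linear Differential Equations', Springer-Verlag, 2003.

\bibitem{RRV} J.A. Ram\'irez, B. Rider \& B. Vir\'ag, \emph{Beta ensembles, stochastic Airy spectrum, and a diffusion}, J. Amer. Math. Soc. {\bf24} (2011), 919--944.

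\bibitem{R1} I. Rumanov, \emph{Classical integrability for beta-ensembles and general Fokker--Planck equations}, J. Math. Phys. {\bf56} (2015), 013508.

\bibitem{R2} I. Rumanov, \emph{Painlev\'e representation of Tracy--Widom$_\beta$ distribution for $\beta=6$}, Comm. Math. Phys. {\bf342} (2016), 843--868.

\bibitem{T} E.C. Titchmarsh, `The Theory of Functions', 2nd ed., Oxford University Press, 1939.

\bibitem{TW1} C.A. Tracy \& H. Widom, \emph{Level-spacing distributions and the Airy kernel}, Comm. Math. Phys. {\bf159} (1994), 151--174.

\bibitem{TW2} C.A. Tracy \& H. Widom, \emph{On orthogonal and symplectic matrix ensembles}, Comm. Math. Phys. {\bf177} (1996), 727--754.

\end{thebibliography}
\end{document}
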